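# Derived mirror symmetry and degree independence for Higgs moduli spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the categorical form of the Hausel–Thaddeus mirror symmetry conjecture. In every rank r and genus g ≥ 2, the SL_r and PGL_r Higgs moduli spaces of degrees prime to r are twisted derived equivalent over the entire Hitchin base. We also prove that the derived category of the smooth GL_r Higgs moduli space is independent of the degree. We extend the Poincaré equivalence across all spectral curves using quantization in positive characteristic, and then restrict its kernel to compactified Prym varieties, following Franco–Hanson–Ruano.

## 1. Introduction

Let $C$ be a smooth projective complex curve of genus $g\ge2$, with a point $c$. Let $r\ge2$, and let $d,e$ be prime to $r$. Write $M_d\to B$ for the Hitchin fibration of stable Higgs bundles of rank $r$ and degree $d$. Let $\check M_d\subset M_d$ be the trace-free locus with fixed determinant, and put $\hat M_e=[\check M_e/\Gamma]$, where $\Gamma=\mathrm{Pic}^0(C)[r]$. Both spaces carry the Brauer class $\alpha$ of the universal projective bundle at $c$.

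Hausel and Thaddeus [HT] proposed that these spaces are mirror partners. The categorical form of their conjecture ([Ha, §2.4], [PT, §1.4]) is the following statement.

**Theorem A.** *There is a Fourier–Mukai equivalence, linear over the trace-free Hitchin base,*
$$D^b(\check M_d,\alpha^{-e})\simeq D^b(\hat M_e,\alpha^{d}).$$

Let $\mathcal M_d\to M_d$ be the $\mathbb G_m$-gerbe given by the classical stack of stable Higgs bundles. A subscript on a derived category denotes the weight of the scalar automorphisms.

**Theorem B.** *The Poincaré line bundle extends to a maximal Cohen–Macaulay sheaf $P$ on $\mathcal M_d\times_B\mathcal M_e$, flat over both factors. It induces an equivalence*
$$\Phi_P:D^b(\mathcal M_d)_{-e}\xrightarrow{\sim}D^b(\mathcal M_e)_d$$
*with inverse kernel $P^\vee[\dim B]$. In particular, $D^b(M_d)\simeq D^b(M_e)$.*

Both equivalences restrict to every Hitchin fibre, including the global nilpotent cone. They prove Conjectures 1.4 and 1.5 of Pădurariu–Toda [PT] for ordinary Higgs bundles with degree and weight both prime to the rank. Degrees not prime to $r$ are not treated here.

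**Previous results.**

- The cohomological conjecture was proved by Groechenig–Wyss–Ziegler [GWZ] and Maulik–Shen [MS]. Groechenig–Shen [GS] proved the version for topological K-theory.
- Derived equivalences were known for smooth spectral curves [HT, DP], integral ones (Arinkin [Ar]), and reduced ones (Melo–Rapagnetta–Viviani [MRV2]). The Prym versions are due to Franco–Hanson–Ruano [FHR] and Groechenig–Shen [GS].
- Toda [T1, T2] proved stack versions over open sets of reduced spectral curves.
- Over the whole base, Pădurariu–Toda [PT, Theorem 1.7] treated rank two with Higgs fields valued in a line bundle of degree greater than $2g$, using a kernel constructed by M. Li. For ordinary rank-two Higgs bundles they obtained a $\mathbb Z/2$-periodic equivalence up to deformation [PT, Theorem 1.9].

To my knowledge, Theorem A was not known for any pair $(r,g)$.

**Method.** The key idea of [FHR], developed there for a single reduced curve, is that the Poincaré sheaf becomes equivariant on restriction to a fibre of the norm map. In §7 we apply this idea to the total spaces and their gerbes, reducing Theorem A to Theorem B.

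For Theorem B, we define $P$ by reflexive extension and test it against very ample bundles. After reduction modulo a large prime $p$, the transforms of suitable test bundles turn out to split an Azumaya algebra of differential operators. They are therefore locally free, and their cohomology is controlled by degeneration to a Frobenius pushforward. This identification only has to be checked in codimension one on $B$. The idea of producing vector bundles by quantization in characteristic $p$ comes from [BMR, BK, BFG].

## 2. Preliminaries

### 2.1. Moduli spaces

Put $n=\dim B=r^2(g-1)+1$. Let $\Sigma\to B$ be the family of spectral curves, with projection $\beta:\Sigma\to C$. A Higgs bundle $(E,\phi)$ corresponds to a spectral sheaf $F$. We use the degree
$$\deg F=\chi(F)+n-1\equiv\deg E\pmod r.$$
This does not affect the theorems. Put $\mathrm{Nm}\,F=\det E\otimes\det(\beta_*\mathcal O)^{-1}$.

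On $\mathcal M_d$ we have line bundles $\Theta=\det R\Gamma(F)^{-1}$ and $\delta=\det E_c$, of weights $-\chi(F)$ and $r$. Call $\Theta^l\otimes\delta^{l'}$ a *standard bundle of level $l$*. One of level $l$ and weight $w$ exists exactly when
$$w\equiv-ld\pmod r.\tag{1}$$
In particular there is a line bundle of weight one. We use it to treat sheaves of fixed weight as sheaves on $M_d$, and write $\mathcal O_\Delta$ for the identity kernel. Let $L$ be the standard bundle of level $r$ and weight zero.

We use these standard facts [Hi, Si, Fa, AB].

- $M_d$ is a connected smooth symplectic variety of dimension $2n$. The map $M_d\to B$ is flat and projective, and $L$ is relatively ample.
- If $N_d$ is the corresponding moduli space of stable vector bundles, the complement of $T^*N_d\subset M_d$ has codimension at least two.
- $H^2(N_d,\mathbb Q)$ is spanned by $c_1(L)$ and $\mathrm{Nm}^*H^2(\mathrm{Pic}^dC,\mathbb Q)$.

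Scaling the Higgs field contracts $B$ to $0$. This gives the *contraction principle*: in a $\mathbb G_m$-scheme proper and equivariant over $B$, every nonempty closed invariant subset meets the fibre over $0$.

### 2.2. Fibres in codimension one

Choose an invariant open set $U\subset B$, with complement of codimension at least two, over which each spectral curve is smooth, or integral with one node, or a union of two smooth curves meeting transversally in two points.

Such a set exists. If $(r,g)\ne(2,2)$, the spectral linear system embeds $T^*C$. By biduality, the general member of a divisor of singular curves has exactly one node. It is irreducible, since two spectral curves have intersection number at least two. If $r=g=2$, the curves are $y^2=q$, with $q$ pulled back from a binary quadratic form, and the assertion is immediate.

Let $Z$ be a geometric fibre of $M_d$ over $U$. The generalized Jacobian $J$ of the spectral curve acts on it by translations $t_u$. Either $Z$ is an abelian variety, or $J$ is an extension of an abelian variety $A$ by $\mathbb G_m$ and $Z$ has the following description [OS].

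There is an infinite cyclic étale cover $\widetilde Z=\bigcup_{i\in\mathbb Z}Z_i$ of $Z$, with a $J$-equivariant map $\rho:\widetilde Z\to A$. Each $Z_i$ is a $J$-invariant $\mathbb P^1$-bundle over $A$. These form a chain, glued along sections $D_i=Z_i\cap Z_{i+1}$ with numerically trivial normal bundles. The deck generator $\gamma$ covers a translation of $A$ and sends $Z_i$ to $Z_{i+\nu}$, where $\nu\in\{1,2\}$.

It follows that the numerically trivial line bundles on $Z$ form an extension of $\mathrm{Pic}^0(A)$ by $\mathbb G_m$. So they all lie in $\mathrm{Pic}^0(Z)$.

### 2.3. The Poincaré sheaf

Over $U$, where $F$ or $F'$ is invertible, set
$$P_{F,F'}=\det R\Gamma(F\otimes F')\otimes\det R\Gamma(F)^{-1}\otimes\det R\Gamma(F')^{-1}\otimes\det R\Gamma(\mathcal O).$$
This line bundle has weights $(e,d)$. It is defined on a smooth open subset of the local complete intersection $\mathcal M_d\times_B\mathcal M_e$, with complement of codimension at least two. **Define $P$ to be its reflexive extension**, and $P^\vee$ to be the dual sheaf. Both are equivariant for scaling.

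The following results hold in characteristic zero or greater than $n$, in all degrees and in families. See [Ar], [MRV1, Theorem C], and [MRV2, Theorem A, the comments after it, and §§4–6].

**(P1)** Over $U$, the sheaves $P$ and $P^\vee$ are flat over both factors and compatible with base change. Both convolutions of $P$ with $P^\vee[n]$ are $\mathcal O_\Delta$.

**(P2)** On a geometric fibre $Z$ over $U$, the map $v\mapsto P_v:=P_{-,v}$ is an isomorphism $J\to\mathrm{Pic}^0(Z)$. In particular $H^0(Z,P_v)=0$ for $v\ne0$.

**(P3)** On these fibres, $(1\times t_v)^*P\cong P\otimes\mathrm{pr}_1^*P_v$, and symmetrically. The bundles $P_v$ and $\delta$ are translation invariant, and $t_u^*\Theta\cong\Theta\otimes P_{-u}$.

Say that a complex $G$ on such a fibre has **type $(a,b)$** if:

- $t_{bw}^*G\otimes P_{aw}\cong G$ for all $w\in J$;
- $\mathrm{Hom}(G,t_u^*G\otimes P_v)=0$ unless $(u,v)=(bw,aw)$ for some $w$;
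- $G$ has only scalar endomorphisms.

By (P3),
$$\Phi_P(t_u^*G\otimes P_v)\cong t_v^*\Phi_P(G)\otimes P_{-u},\tag{2}$$
and the same holds for $P^\vee$ with both signs on the right reversed. Consequently:

- a standard bundle of level $l$, twisted by any $P_v$, has type $(l,1)$;
- tensoring with it changes type $(a,b)$ to $(a+lb,b)$;
- both $\Phi_P$ and $\Phi_{P^\vee}$ change type $(a,b)$ to $(-b,a)$.

### 2.4. Reduction modulo $p$

Spread out these objects, and finitely many others specified below, over a finitely generated ring $\Lambda\subset\mathbb C$. After localizing $\Lambda$, the preceding geometric statements hold on its geometric fibres. For every large prime $p$ there is a homomorphism $\Lambda\to k=\overline{\mathbb F}_p$.

The reduction of $P$ is still the reflexive extension. Indeed, $P$ is the kernel of a map of vector bundles, and generic flatness preserves this presentation. The same applies to $P^\vee$.

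Numerically trivial line bundles on the geometric fibres of a projective morphism over a noetherian base form a bounded family [SGA6, XIII, 4.6–4.7]. Serre vanishing therefore has the following uniform form.

**(V)** Given a bounded family of sheaves $\mathcal F$ on the geometric fibres of $M_d\to B_\Lambda$, there is a $j_0$ such that $\mathcal F\otimes L^j\otimes\xi$ is globally generated and has no higher cohomology for all $j\ge j_0$ and all numerically trivial $\xi$. The same holds on products of two fibres, for $L^j\boxtimes L^{j'}$ with $j,j'\ge j_0$.

The bound is independent of $p$.

## 3. Stability on the fibres over $U$

Let $Z$ be a fibre over $U$. For a pure $n$-dimensional sheaf $\mathcal F$, put $x=rj$ and define its slope by
$$\chi(\mathcal F\otimes L^j)=\mathrm{mult}(\mathcal F)\bigl(x^n+n\mu(\mathcal F)x^{n-1}+\cdots\bigr).$$
We have $\chi(L^j)=x^n$. Thus the multiplicity equals the rank when the rank is the same on all components. Stability always means slope stability.

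We use three facts about vector bundles on an abelian variety, valid in any characteristic.

- A semi-homogeneous bundle, meaning one whose translates are twists of it by line bundles, satisfies $\chi=\mathrm{rk}\int\exp(c_1/\mathrm{rk})$ [Mu1].
- A bundle is homogeneous if and only if it is filtered by elements of $\mathrm{Pic}^0$, if and only if its Fourier transform has finite support [Mu1, Mu2]. In particular homogeneity is open in families.
- A bundle whose pullback to every smooth projective curve is semistable of degree zero is homogeneous [MN, La].

**Lemma 1.** *Let $Z$ be a geometric fibre over $U$, and let $\mathcal F$ be pure of dimension $n$.*

1. *If $b>0$ and $t_{bw}^*\mathcal F\otimes P_{aw}\cong\mathcal F$ for all $w$, the Hilbert polynomial of $\mathcal F$ is divisible by $(x+a/b)^{n-1}$.*
2. *Suppose $\mathcal F$ is translation invariant of slope zero, and $H^0(\mathcal F\otimes P_v)=0$ for all but finitely many $v$. Then $\mathcal F$ is semistable.*

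*Proof.* For smooth $Z$, both claims follow from the facts above. Suppose $Z$ is singular.

(1) Let $\mathcal F_i\subset\mathcal F|_{\widetilde Z}$ be the subsheaf of sections supported on $Z_i$. The quotient by $\bigoplus\mathcal F_i$ is $\bigoplus\mathcal Q_i$, with $\mathcal Q_i$ a sheaf on $D_i$. Each piece $\mathcal E=\mathcal F_i$ or $\mathcal Q_i$ inherits the invariance of $\mathcal F$.

Write $L|_{Z_i}=\mathcal O(c_iD_i)\otimes\rho^*L_i'$. All the $L_i'$ have the same ample numerical class $L'$. The pullback of $P_{-rw}=t_w^*L\otimes L^{-1}$ to $Z_i$ is $\rho^*(t_w^*L'\otimes L'^{-1})$. Hence each $R^q\rho_*(\mathcal E\otimes L^j)$ is a semi-homogeneous bundle on $A$, with
$$c_1\equiv\mathrm{rk}\cdot(x+a/b)L'/r.$$
Let $\epsilon(\mathcal E)$ be the Euler characteristic of $\mathcal E$ on the generic fibre of $\rho$. Summing over one period gives
$$\chi(\mathcal F\otimes L^j)=\frac{\chi(L')}{r^{n-1}}\Bigl(x+\frac ab\Bigr)^{n-1}\sum_{i=1}^{\nu}\bigl(\epsilon(\mathcal F_i\otimes L^j)+\epsilon(\mathcal Q_i)\bigr).\tag{3}$$
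The sum is linear in $j$, which proves (1).

(2) The maximal destabilizing subsheaf of an invariant sheaf is invariant. It therefore suffices to show that an invariant sheaf $\mathcal F$ of positive slope has $H^0(\mathcal F\otimes P_v)\ne0$ for infinitely many $v$.

By (3) with $a=0$, positive slope means
$$\epsilon_0:=\sum_{i=1}^\nu\bigl(\epsilon(\mathcal F_i)+\epsilon(\mathcal Q_i)\bigr)>0.$$
Let $\mathcal G$ be the subsheaf of sections supported on $Z_1\cup\dots\cup Z_{m\nu}$. Then $\epsilon(\mathcal G)=m\epsilon_0-\epsilon(\mathcal Q_0)$, which is positive for large $m$. Thus $\rho_*\mathcal G$ is a nonzero homogeneous bundle. For some $\eta\in\mathrm{Pic}^0(A)$, we obtain a nonzero section $\sigma$ of $\mathcal F|_{\widetilde Z}\otimes\rho^*\eta$ supported on finitely many components.

Choose a $\gamma$-linearization of $\rho^*\eta$. Rescaling it by nonzero scalars $z$ gives pairwise distinct numerically trivial bundles $\zeta_z$ on $Z$. The locally finite sum $\sum_i z^i\gamma^{i*}\sigma$ descends to a section of $\mathcal F\otimes\zeta_z$. At a stalk where $\sigma\ne0$, this sum is a nonzero Laurent polynomial in $z$. It is therefore nonzero for all but finitely many $z$. By (P2), each $\zeta_z$ is some $P_v$. ∎

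**Lemma 2.** *Let $Z$ be the fibre over a field-valued point $\mathrm{Spec}\,\kappa\to U$, and assume $Z$ is irreducible over $\kappa$. Let $W$ be a vector bundle on $Z$.*

1. *If $\mathcal End\,W$ is semistable, so is $W$.*
2. *Suppose $W$ has rank $b^n$, slope $a/b$, and geometric type $(a,b)$, with $b>0$ and $\gcd(a,b)=1$. Then $W$ is geometrically stable.*

*Proof.* On the integral scheme $Z$ we have $\mu(W^\vee\otimes\mathcal F)=\mu(W^\vee)+\mu(\mathcal F)$. Applying this to subsheaves of $W$ proves (1).

For (2), multiplication by $b$ on $J$ is surjective with finite kernel. So $\mathcal End\,W_{\bar\kappa}$ satisfies the hypotheses of Lemma 1(2). By (1), $W$ is semistable, hence geometrically semistable.

Let $\mathcal G\subset W_{\bar\kappa}$ be the sum of all stable subsheaves of slope $a/b$. It is nonzero and has slope $a/b$. It is Galois invariant, so its rank $s$ is the same on every component. It is also invariant under $t_{bw}^*(-)\otimes P_{aw}$. By Lemma 1(1), its Hilbert polynomial is $s(x+a/b)^n$. Integrality at $x=0$ forces $s=b^n$.

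Thus $W_{\bar\kappa}$ is a direct sum of stable sheaves outside codimension two. The projectors onto the summands extend, because $Z$ is Cohen–Macaulay. Since $W_{\bar\kappa}$ has only scalar endomorphisms, there is just one summand. ∎

## 4. Vector bundles from quantization

In §§4–5 we work over $k=\overline{\mathbb F}_p$, with $p$ large. Let $S$ be the spectrum of the strict henselization of $B$ at $0$, with function field $K$. Put $Y=M_e$ and $N=N_e$, and let $Y_0$ be the fibre over $0$.

**Lemma 3.** *We have $H^2(Y,\mathbb Q_\ell)=H^2(Y_S,\mathbb Q_\ell)$, and this group injects into $H^2(Y_{\bar K},\mathbb Q_\ell)$. A line bundle on $Y_S$ that is numerically trivial on the generic fibre is so on all fibres. The fibre over each codimension-one point of $S$ is irreducible over its residue field.*

*Proof.* By contraction and proper base change, both groups equal $H^2(Y_0,\mathbb Q_\ell)$. By §2.1, purity, and smooth proper base change for $N$, they are spanned by $L$ and classes from $\mathrm{Pic}^eC$. On $Y_{\bar K}$ the norm is surjective with positive-dimensional fibres, and $L$ is ample. This proves injectivity, and hence the second assertion.

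Suppose a codimension-one fibre were reducible. The closure of one component would define a line bundle trivial on the generic fibre. It would have positive degree on a suitable curve in an adjacent component, a contradiction. ∎

**Proposition 4.** *There are vector bundles $V_i$, $i\in\mathbb Z$, of rank $p^n$ on $Y_S$ with the following properties.*

1. *On $Y_{\bar K}$, the bundle $\mathcal End\,V_i$ is homogeneous and $c_1(V_i)\equiv ip^{n-1}L$. Thus $V_i$ has slope $ri/p$.*
2. *$\mathcal End\,V_i$ is semistable on the fibre over every point of $S$ of codimension at most one.*
3. *If $R\Gamma(Y_0,L^{i-j})$ is concentrated in degree $n$, so is $R\Gamma(Y_0,V_i\otimes V_j^\vee)$.*

*Proof.* For a smooth variety $Q$, let $D_{Q,\hbar}$ be the Rees algebra of crystalline differential operators. The central elements $f^p$ and $\partial^p-\hbar^{p-1}\partial^{[p]}$ make it a vector bundle of rank $p^{2\dim Q}$ on $(T^*Q)^{(1)}\times\mathbb A^1$. At $\hbar=0$ it is $\mathrm{Fr}_*\mathcal O$, and at $\hbar=1$ it is an Azumaya algebra [BMR]. We apply this construction to inverse Frobenius twists, so that the resulting bundles live on the original spaces, and omit twists from the notation.

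Put $\lambda_i=\omega_N^{(p+1)/2}\otimes L^i$ and
$$\mathcal D_{ij}=\lambda_i\otimes D_{N,\hbar}\otimes\lambda_j^{-1}.$$
These bundles on $T^*N\times\mathbb A^1$ are equivariant for $t\cdot(\phi,\hbar)=(t^p\phi,t\hbar)$. The contraction principle applies to this action over $B\times\mathbb A^1$.

**Step 1: the $\mathcal D_{ij}$ extend to vector bundles on $Y\times\mathbb A^1$.**

We use Hamiltonian reduction as in [BFG]. Choose a smooth open subscheme $Q$ of a Quot scheme, with its projective linear group $\mathsf G$, parametrizing all bundles that underlie points of $Y$. The stable part $\widetilde Y$ of the zero fibre of the moment map on $T^*Q$ is a principal $\mathsf G$-bundle over $Y$. This presentation is among the data spread out in §2.4.

Extend the $\lambda_i$ to the smooth stack $[Q/\mathsf G]$. Let $\mathcal E$ be the quotient of $\lambda_i\otimes D_{Q,\hbar}\otimes\lambda_j^{-1}$ by the image of right multiplication by $\mathrm{Lie}\,\mathsf G$. For $z\in\mathrm{Lie}\,\mathsf G$, the element $z^p-\hbar^{p-1}z^{[p]}$ is the corresponding central moment-map function, and it kills $\mathcal E$. So $\mathcal E$ restricts to a coherent sheaf on $\widetilde Y\times\mathbb A^1$.

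Over $T^*N$, the sheaf $\mathcal E$ is obtained by pulling $\mathcal D_{ij}$ back along the principal bundle over $N$. It is locally free there, of rank $p^{2n+\dim\mathsf G}$. At $\hbar=0$ it is the Frobenius pushforward of a line bundle on the smooth variety $\widetilde Y$, so its fibres have the same dimension. The locus of larger fibre dimension is closed and invariant, hence empty by contraction. Thus $\mathcal E$ is locally free.

The Frobenius kernel $\mathsf G_1$ acts linearly on the fibres of $\mathcal E$. At $\hbar=0$, each fibre is the space of sections of an equivariant line bundle on a $\mathsf G_1$-torsor over a finite scheme. It is therefore an injective, equivalently projective, $\mathsf G_1$-module. Projectivity is open, so it holds everywhere by contraction.

It follows that $\mathcal E^{\mathsf G_1}$ is a vector bundle. It is equivariant for $\mathsf G/\mathsf G_1$ and descends to $Y\times\mathbb A^1$. Over $T^*N$ this descent is $\mathcal D_{ij}$.

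Keep the name $\mathcal D_{ij}$ for the extension. Since $Y\setminus T^*N$ has codimension at least two, products and isomorphisms extend uniquely. Hence
$$\mathcal D_{ij}|_{\hbar=0}\cong\mathrm{Fr}_*L^{i-j},\tag{4}$$
and at $\hbar=1$ the $\mathcal D_{ij}$ are Morita bimodules between Azumaya algebras.

**Step 2: $\mathcal A=\mathcal D_{00}|_{\hbar=1}$ splits on $Y_S$.**

This follows ideas of [BB, Gr]. For smooth $T$, the boundary maps of the Cartier sequence give an additive map
$$\mathrm{br}:H^0(T,\Omega^1)\to\mathrm{Br}(T).$$
It commutes with pullback and with finite étale trace. Up to sign, the class of differential operators is $\mathrm{br}$ of the Liouville form [OV, §4]. So $[\mathcal A]=\pm\mathrm{br}(\theta)$, where $\theta$ is the Liouville form on $Y$.

Let $\theta_\Sigma$ be the pullback of the Liouville form of $T^*C$ to the smooth total space $\Sigma$. Its Brauer class vanishes on $\Sigma_S$. Indeed, an Azumaya algebra on a proper flat curve over $S$ splits on the closed fibre by Tsen's theorem, and the splitting lifts because coherent $H^2$ vanishes (see [Gr]).

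Fix $l\gg0$. Let $T\to U$ parametrize reduced divisors $D$ of degree $e+rl$, in the smooth loci of the spectral curves, for which $\mathcal O(D)\otimes\beta^*\mathcal O(-lc)$ is stable. It is smooth and surjective over $U$, and has an Abel map $a:T\to Y$.

On a smooth Hitchin fibre, $\theta$ evaluates on a tangent vector in $H^1(\mathcal O_{\Sigma_s})$ by Serre pairing with $\theta_\Sigma$. Thus, with the appropriate sign convention,
$$a^*\theta-\mathrm{Tr}_{D/T}\theta_\Sigma$$
vanishes along the fibres of $T$ over the smooth locus of $B$. There it extends to the relative symmetric power, which is smooth and proper. So it is pulled back from a form $\eta$ on that locus. Since $T\to U$ is smooth and surjective, $\eta$ is regular on $U$, and hence on $B$.

As $\mathrm{Br}(S)=0$, we conclude that $a^*[\mathcal A]$ vanishes on $T_S$. The function field of $T_K$ is purely transcendental over that of $Y_K$, since the symmetric power is a projectivized vector bundle over the fine moduli space $Y_K$. So $[\mathcal A]$ vanishes at the generic point of $Y_S$, and therefore on the regular scheme $Y_S$.

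Write $\mathcal A|_{Y_S}=\mathcal End\,V_0$ and put $V_i=\mathcal D_{i0}|_{\hbar=1}\otimes_{\mathcal A}V_0$. Then on $Y_S$,
$$V_i\otimes V_j^\vee\cong\mathcal D_{ij}|_{\hbar=1}.\tag{5}$$

**Step 3: first Chern classes.**

Let $\iota$ send $\phi$ to $-\phi$. Since $\lambda_0^2\otimes\omega_N^{-1}$ is a $p$-th power, taking formal adjoints gives $\mathcal A^{\mathrm{op}}\cong\iota^*\mathcal A$. Hence $V_0^\vee\cong\iota^*V_0\otimes H$ for a line bundle $H$.

The involution $\iota$ belongs to a connected group acting on $Y$. By Lemma 3 it acts trivially on $H^2(Y_S,\mathbb Q_\ell)$. Thus $-2c_1(V_0)=p^nc_1(H)$. Since $p$ is odd, $c_1(V_0)$ is $p^n$ times the class of a line bundle. Twist $V_0$ so that $c_1(V_0)=0$.

Now $\mathrm{Pic}(Y\times\mathbb A^1)=\mathrm{Pic}(Y)$, and
$$\det\mathrm{Fr}_*L^i\cong\det\mathrm{Fr}_*\mathcal O\otimes L^{ip^{2n-1}}.$$
Equations (4) and (5) give $c_1(V_i)=ip^{n-1}c_1(L)$.

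**Step 4: restriction to fibres.**

Let $Z$ lie over a closed point of $U$, and put $\mathcal H=(\mathrm{Fr}_*\mathcal O_Y)|_Z$. Every translation of $Z$ extends to an automorphism of $Y$ étale locally on $U$. So $\mathcal H$ is translation invariant. It is homogeneous when $Z$ is smooth, and has slope zero for every $Z$ by flatness. Openness of homogeneity, together with equivariance, completes (1).

The scheme $\mathrm{Fr}^{-1}Z$ is a flat thickening of $Z$ over an Artin local ring. Therefore $\mathrm{Fr}^*P_v$ is filtered by copies of $P_{pv}$. By (P2), $H^0(\mathcal H\otimes P_v)=0$ unless $pv=0$. Lemma 1(2) shows that $\mathcal H$ is semistable.

Slope semistability is open in flat projective families [HL, §2.3]. So the locus in $U\times\mathbb A^1$ where $\mathcal D_{ii}$ is unstable is closed, invariant, and disjoint from $U\times\{0\}$.

This locus contains no divisor. The closure of one would have a weighted homogeneous equation $f(s,\hbar)$ of positive degree. But $f(s,0)$ would have no zeros on $U$, and so would be a nonzero constant. By equivariance, the unstable locus at $\hbar=1$ therefore has codimension at least two. This proves (2).

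Finally, $(\mathrm{Fr}_*L^{i-j})|_{Y_0}$ is filtered by Frobenius pushforwards of $L^{i-j}|_{Y_0}$. Semicontinuity and equivariance along $\{0\}\times\mathbb A^1$, with (4) and (5), prove (3). ∎

## 5. The splitting bundles are Fourier transforms

Let $f$ be prime to $r$. Let $\Xi$ be an equivalence over $U$, from a weight category of $\mathcal M_f$ to the weight-zero category of $\mathcal M_e$, composed of Poincaré transforms (with kernels $P$ or $P^\vee$) and tensor products with standard bundles. Put $U_S=U\times_BS$.

**Proposition 5.** *Let $I$ be a standard bundle in the source of $\Xi$. Suppose that, for every fibrewise numerically trivial $\xi\in\mathrm{Pic}(M_{f,S})$, the transform $\Xi(I\otimes\xi)$ is a vector bundle over $U_S$ of rank $p^n$ and type $(a,p)$, with $p\nmid a$.*

*Let $V$ be one of the bundles $V_i$ or $V_i^\vee$, of slope $a/p$. Then there is such a $\xi$ with $\Xi(I\otimes\xi)\cong V$ over $U_S$.*

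*Proof.* First work on $Y_{\bar K}$, and put $W^0=\Xi(I)$. Its type gives $c_1(W^0)\equiv c_1(V)$. Thus $\mathcal H=W^{0\vee}\otimes V$ has numerically trivial determinant and homogeneous endomorphism bundle. Its pullback to any smooth projective curve is consequently semistable of degree zero, so $\mathcal H$ is homogeneous.

There is therefore a nonzero map $W^0\otimes P_v\to V$ for some $v$. By Lemma 2, the source is stable and the target is semistable. They have equal rank and slope, so the map is an isomorphism. By (2) and (P3), $\Xi^{-1}(V_{\bar K})$ is a numerically trivial twist of $I$.

Flat descent gives $\Xi^{-1}(V_K)=I\otimes\xi_K$ for a numerically trivial line bundle $\xi_K$. Extend it to $\xi$ on the regular scheme $M_{f,S}$. By Lemma 3, $\xi$ is numerically trivial on every fibre.

Put $W=\Xi(I\otimes\xi)$. We have an isomorphism $W_K\to V_K$. Since $S$ is factorial, we may multiply it by an element of $K^\times$ so that it is regular, and nonzero on the fibre, over every codimension-one point of $S$.

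Each such fibre is irreducible by Lemma 3. On it, $W$ is stable and $V$ is semistable, by Lemma 2 and Proposition 4(2). Their Hilbert polynomials agree by flatness, so the map is an isomorphism there. A map of vector bundles that is an isomorphism outside codimension two on a regular scheme extends to an isomorphism. ∎

## 6. Proof of Theorem B

Return to characteristic zero, with $X=M_d$ and $Y=M_e$.

### 6.1. Flatness

Suppose $P$ is not flat over $Y$. By contraction there is a point $y\in Y_0$ for which the sheaves
$$\mathcal T_i=\mathcal Tor_i^{\mathcal O_Y}(P,\mathbb C(y)),\qquad0\le i\le2n,$$
on $X_0$ satisfy $\mathcal T_1\ne0$. Spread out $y$ and these sheaves, so that their formation commutes with reduction and $\mathcal T_1$ remains nonzero.

Choose a large prime $p$ with $pd\equiv e\pmod r$, and reduce modulo $p$. By (1), there is a standard bundle $I$ on $\mathcal M_d$ of level $p$ and weight $-e$. As $p$ grows, $I$ is a fixed bundle times a growing power of $L$, so (V) applies to it.

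Fix a standard bundle $H$ on $\mathcal M_e$ of weight $-d$. Its level $l$ satisfies $le\equiv d\pmod r$, so $lp-1=ri$ for an integer $i$.

By (P1) and (V), every $H\otimes\Phi_P(I\otimes\xi)$ is a vector bundle over $U_S$. Its rank is $p^n$ and its type is $(lp-1,p)$. Proposition 5 gives a $\xi$ for which it is isomorphic to $V_i$.

The sheaf $P$ is the direct image of its restriction over $U$, and the same is then true of $\mathrm{pr}_{Y*}(P\otimes I\otimes\xi)$. Hence
$$H\otimes\mathrm{pr}_{Y*}(P\otimes I\otimes\xi)\cong V_i\quad\text{on all of }Y_S.\tag{6}$$

Put $\mathcal C=R\mathrm{pr}_{Y*}(P\otimes I\otimes\xi)$. By derived base change and (V), the complex $\mathcal C\otimes^Lk(y)$ has no positive cohomology, and
$$H^{-1}(\mathcal C\otimes^Lk(y))=H^0(X_0,\mathcal T_1\otimes I\otimes\xi)\ne0.$$
By Nakayama's lemma, the first assertion shows that $\mathcal C$ is concentrated in degree zero near $y$. It is then locally free by (6), contradicting the second assertion.

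Thus $P$ is flat over $Y$. For $P^\vee$, reverse the weights and take $pd\equiv-e\pmod r$. Flatness over $X$ follows by symmetry. This holds for all $d,e$ prime to $r$.

### 6.2. The convolution

As in [Ar], consider
$$\mathcal K=R\mathrm{pr}_{13*}(\mathrm{pr}_{12}^*P\otimes\mathrm{pr}_{32}^*P^\vee),$$
where the projection is $X\times_BY\times_BX\to X\times_BX$. By §6.1, the tensor product is also the derived one and is flat over $B$. Let $\mathcal K_0$ be the derived restriction to $X_0\times X_0$.

**Claim.** *$\mathcal K_0$ is concentrated in degree $n$.*

Spread out $\mathcal K_0$ and its cohomology sheaves compatibly with base change. Also spread out the Poincaré sheaf $P'$ on $\mathcal M_{-d}\times_B\mathcal M_d$, and the flatness statements of §6.1.

Fix a large integer $m\equiv-1\pmod r$. Let $I'$ be the standard bundle on $\mathcal M_{-d}$ of level $m$ and weight $-d$. By (V) and Serre duality, we can choose $m$ so that the following hold in all large characteristics.

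- $R\Gamma(Y_0,L^{-(m+1)/r})$ is concentrated in degree $n$.
- For every fibrewise numerically trivial $\xi'$, the transform $E_{\xi'}=\Phi_{P'}(I'\otimes\xi')$ is a vector bundle over all of $S$, compatible with base change.

The bundles $E_{\xi'}$ have rank $m^n$ and weight $-d$, and have type $(-1,m)$ over $U_S$. Their restrictions to fibres form a bounded family, because the restrictions of the $\xi'$ do.

Choose a large $q$ such that
$$-qd\equiv d+e\pmod r,\qquad p=qm-1\text{ is prime}.$$
Dirichlet's theorem applies: $qm-1$ is prime to $m$, and $(qm-1)d\equiv e\pmod r$ shows that it is prime to $r$. Reduce modulo $p$.

Take $I,H,l,i,\xi$ as in §6.1, and put $G_1=I\otimes\xi$. By (6) and (V),
$$H\otimes\Phi_P(G_1)\cong V_i,\qquad ri=lp-1.$$

Let $H'$ be the standard bundle on $\mathcal M_d$ of level $q$ and weight $d+e$. Then $G_2=H'\otimes E_{\xi'}$ has weight $e$ and type $(p,m)$. By (V), $H^{-1}\otimes\Phi_{P^\vee}(G_2)$ is a vector bundle on $Y_S$ for every $\xi'$. It has weight zero and type $(-m-lp,p)$. Its rank, computed on a smooth fibre, is
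$$m^n(q-1/m)^n=p^n.$$
Define the integer $j$ by $rj=m+lp$. Apply Proposition 5 to $I'$ and
$$\Xi=H^{-1}\otimes\Phi_{P^\vee}\bigl(H'\otimes\Phi_{P'}(-)\bigr).$$
It gives a $\xi'$ with $H^{-1}\otimes\Phi_{P^\vee}(G_2)\cong V_j^\vee$ over $U_S$, hence on all of $Y_S$.

The projection formula and base change now give
$$R\Gamma\bigl(X_0\times X_0,\mathcal K_0\otimes(G_1\boxtimes G_2)\bigr)\cong R\Gamma(Y_0,V_i\otimes V_j^\vee).\tag{7}$$
Since $i-j=-(m+1)/r$, Proposition 4(3) shows that the right side is concentrated in degree $n$.

The integer $m$ was fixed before $q$. So (V) applies, for large $q$, to each of the finitely many sheaves $\mathcal H^s(\mathcal K_0)\otimes(G_1\boxtimes G_2)$. Each is globally generated and has no higher cohomology. Equation (7) forces $\mathcal H^s(\mathcal K_0)=0$ for $s\ne n$, in characteristic $p$ and therefore in characteristic zero. This proves the claim.

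By the local flatness criterion, $\mathcal K[n]$ is a $B$-flat sheaf near the fibre over $0$. By contraction it is so everywhere. A $B$-flat coherent sheaf has depth at least two along the preimage of $B\setminus U$, so it is the direct image of its restriction over $U$. This applies to both $\mathcal K[n]$ and $\mathcal O_\Delta$. By (P1),
$$\mathcal K\cong\mathcal O_\Delta[-n].\tag{8}$$
Interchanging $d$ and $e$ and transposing gives the other convolution. Thus $\Phi_P$ is an equivalence with inverse kernel $P^\vee[n]$.

### 6.3. The Cohen–Macaulay property

For $y\in Y$, regard the restriction $P_y$ as a compactly supported sheaf on $X$. By Serre duality, the right adjoint of $\Phi_P$ sends $\mathcal O_y$ to $R\mathcal Hom_X(P_y,\mathcal O_X)[2n]$. The inverse sends it to $(P^\vee)_y[n]$.

These objects agree, so $\mathcal Ext_X^s(P_y,\mathcal O_X)=0$ for $s\ne n$. Hence $P_y$ is Cohen–Macaulay of dimension $n$. Flatness over the smooth variety $Y$ shows that $P$ is maximal Cohen–Macaulay. So is its dual, since $X\times_BY$ is Gorenstein. This proves Theorem B. ∎

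## 7. Restriction to Prym varieties: proof of Theorem A

Let $B^\circ\subset B$ be the trace-free base, with preimages $X^\circ,Y^\circ$. Take $\check X\subset X^\circ$ to be the fibre $\mathrm{Nm}\,F\cong\mathcal O(dc)$, and define $\check Y$ similarly. Other choices of determinant give isomorphic spaces by tensoring with line bundles.

The Jacobian $J_C$ acts on $\mathcal M_e$ by tensoring with line bundles trivialized at $c$. We have
$$Y^\circ=(J_C\times\check Y)/\Gamma,\qquad\hat Y=[Y^\circ/J_C]=[\check Y/\Gamma].$$
The bundle $E_c$ descends, with weight one, to the quotient gerbe over $\hat Y$. Thus that gerbe has class $\alpha$, as does the restricted gerbe over $\check X$.

Let $\pi:Y^\circ\to\hat Y$ be the quotient map. Since $\Gamma$ acts trivially on $H^*(J_C,\mathcal O)$,
$$R\pi_*\mathcal O\cong\bigoplus_{s=0}^g\mathcal O\otimes\textstyle\bigwedge^s\mathbb C^g[-s].\tag{9}$$

**The kernel.** Where $F$ and $F'$ are invertible, $P_{F,F'}$ is their Deligne pairing. Bilinearity and the norm formula give
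$$P_{F,F'\otimes\beta^*\eta}\cong P_{F,F'}\otimes\langle\mathrm{Nm}\,F,\eta\rangle_C,\qquad\eta\in J_C,\tag{10}$$
compatibly with products in $\eta$. This is the relative form of the identity used in [FHR]. The locus in question has complement of codimension at least two. So (10) and its compatibility extend everywhere by reflexivity.

For $F\in\check X$, the last factor in (10) is $\eta_c^{\otimes d}$, which is trivialized multiplicatively. Therefore the restrictions of $P$ and $P^\vee$ to $\check X\times_{B^\circ}Y^\circ$ are $J_C$-equivariant. They descend to twisted sheaves $\mathcal R$ and $\mathcal R'$ on $\check X\times_{B^\circ}\hat Y$.

By Theorem B, these are mutually dual maximal Cohen–Macaulay sheaves. They are flat over both factors, since the factors are smooth and the projections are flat. We obtain
$$\Psi=\Phi_{\mathcal R}:D^b(\check X,\alpha^{-e})\to D^b(\hat Y,\alpha^d).$$
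The map $\check X\to B^\circ$ has relative dimension $n-g$ and trivial relative dualizing sheaf. By Grothendieck duality, the right adjoint $\Psi'$ has kernel $\mathcal R'[n-g]$.

**Full faithfulness.** Let $\mathcal L$ be the convolution of $\mathcal R$ and $\mathcal R'$ on $\check X\times_{B^\circ}\check X$. This subscheme of $X\times_BX$ is a fibre of the flat map
$$(\mathrm{tr},\mathrm{Nm},\mathrm{Nm}):X\times_BX\to H^0(\omega_C)\times\mathrm{Pic}^dC\times\mathrm{Pic}^dC.$$
The sheaf on the triple product defining $\mathcal K$ is maximal Cohen–Macaulay, so its restriction to this fibre has no higher Tor. By base change and (9), the derived restriction of $\mathcal K$ is
$$\bigoplus_{s=0}^g\mathcal L\otimes\textstyle\bigwedge^s\mathbb C^g[-s].$$

On the other hand, $X\to H^0(\omega_C)\times\mathrm{Pic}^dC$ is smooth. By (8) and the Koszul resolution, the same restriction has cohomology $\mathcal O_\Delta\otimes\bigwedge^s\mathbb C^g$ in degree $n-s$, for $0\le s\le g$.

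Comparing the lowest and highest nonzero degrees gives $\mathcal L\cong\mathcal O_\Delta[g-n]$. Hence $\Psi'\Psi\cong\mathrm{id}$. For an adjoint pair, any such natural isomorphism implies that the unit is invertible [Jo, A1.1.1]. So $\Psi$ is fully faithful.

**Essential surjectivity.** It suffices to show that $\Psi'(G)=0$ implies $G=0$. Apply the inverse equivalence of Theorem B, base changed to $B^\circ$, to $\pi^*G$. Up to shift, the derived fibre of the result at a point $F\in X^\circ$ over $s\in B^\circ$ is
$$R\Gamma(Y_s,(P^\vee)_F\otimes^L\pi^*G).\tag{11}$$
If $F\in\check X$, this vanishes by (9) and $\Psi'(G)=0$.

Otherwise, pull back along the finite étale cover $J_C\times\check Y_s\to Y_s$. By (10) and the Künneth formula, (11) is a direct summand of a tensor product with the factor
$$R\Gamma(J_C,\langle\mathrm{Nm}\,F,-\rangle_C^{-1}).$$
This factor vanishes, because the line bundle is a nontrivial element of $\mathrm{Pic}^0(J_C)$.

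All derived fibres therefore vanish, so $\pi^*G=0$ and $G=0$. This proves Theorem A. ∎

All the kernels are flat over both factors, so the two equivalences and their inverses restrict by base change to every Hitchin fibre.

## References

[AB] M. Atiyah, R. Bott, *The Yang–Mills equations over Riemann surfaces*, Phil. Trans. R. Soc. A 308 (1983).

[Ar] D. Arinkin, *Autoduality of compactified Jacobians for curves with plane singularities*, J. Algebraic Geom. 22 (2013).

[BB] R. Bezrukavnikov, A. Braverman, *Geometric Langlands correspondence for D-modules in prime characteristic: the GL(n) case*, Pure Appl. Math. Q. 3 (2007).

[BFG] R. Bezrukavnikov, M. Finkelberg, V. Ginzburg, *Cherednik algebras and Hilbert schemes in characteristic p*, Represent. Theory 10 (2006).

[BK] R. Bezrukavnikov, D. Kaledin, *McKay equivalence for symplectic resolutions of quotient singularities*, Proc. Steklov Inst. Math. 246 (2004).

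[BMR] R. Bezrukavnikov, I. Mirković, D. Rumynin, *Localization of modules for a semisimple Lie algebra in prime characteristic*, Ann. of Math. 167 (2008).

[DP] R. Donagi, T. Pantev, *Langlands duality for Hitchin systems*, Invent. Math. 189 (2012).

[Fa] G. Faltings, *Stable G-bundles and projective connections*, J. Algebraic Geom. 2 (1993).

[FHR] E. Franco, R. Hanson, J. Ruano, *Fourier–Mukai transform for fine compactified Prym varieties*, arXiv preprint (2022).

[Gr] M. Groechenig, *Moduli of flat connections in positive characteristic*, Math. Res. Lett. 23 (2016).

[GS] M. Groechenig, S. Shen, *Complex K-theory of moduli spaces of Higgs bundles*, arXiv:2212.10695.

[GWZ] M. Groechenig, D. Wyss, P. Ziegler, *Mirror symmetry for moduli spaces of Higgs bundles via p-adic integration*, Invent. Math. 221 (2020).

[Ha] T. Hausel, *Enhanced mirror symmetry for Langlands dual Hitchin systems*, Proc. ICM 2022.

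[Hi] N. Hitchin, *The self-duality equations on a Riemann surface*, Proc. London Math. Soc. 55 (1987).

[HL] D. Huybrechts, M. Lehn, *The geometry of moduli spaces of sheaves*, 2nd ed., Cambridge (2010).

[HT] T. Hausel, M. Thaddeus, *Mirror symmetry, Langlands duality, and the Hitchin system*, Invent. Math. 153 (2003).

[Jo] P. Johnstone, *Sketches of an elephant*, vol. 1, Oxford (2002).

[La] A. Langer, *On the S-fundamental group scheme II*, J. Inst. Math. Jussieu 11 (2012).

[MN] V. Mehta, M. Nori, *Semistable sheaves on homogeneous spaces and abelian varieties*, Proc. Indian Acad. Sci. 93 (1984).

[MRV1] M. Melo, A. Rapagnetta, F. Viviani, *Fourier–Mukai and autoduality for compactified Jacobians I*, J. Reine Angew. Math. 755 (2019).

[MRV2] M. Melo, A. Rapagnetta, F. Viviani, *Fourier–Mukai and autoduality for compactified Jacobians II*, Geom. Topol. 23 (2019).

[MS] D. Maulik, J. Shen, *Endoscopic decompositions and the Hausel–Thaddeus conjecture*, Forum Math. Pi 9 (2021).

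[Mu1] S. Mukai, *Semi-homogeneous vector bundles on an abelian variety*, J. Math. Kyoto Univ. 18 (1978).

[Mu2] S. Mukai, *Duality between D(X) and D(X̂) with its application to Picard sheaves*, Nagoya Math. J. 81 (1981).

[OS] T. Oda, C. S. Seshadri, *Compactifications of the generalized Jacobian variety*, Trans. Amer. Math. Soc. 253 (1979).

[OV] A. Ogus, V. Vologodsky, *Nonabelian Hodge theory in characteristic p*, Publ. Math. IHÉS 106 (2007).

[PT] T. Pădurariu, Y. Toda, *Quasi-BPS categories for Higgs bundles*, arXiv:2408.02168.

[SGA6] S. Kleiman, *Les théorèmes de finitude pour le foncteur de Picard*, SGA 6, Exposé XIII.

[Si] C. Simpson, *Moduli of representations of the fundamental group of a smooth projective variety I, II*, Publ. Math. IHÉS 79, 80 (1994).

[T1] Y. Toda, *A proof of Dolbeault geometric Langlands for GL₂ with reduced spectral curves*, arXiv:2602.09359.

[T2] Y. Toda, *The Dolbeault geometric Langlands correspondence for type A groups beyond the elliptic locus*, arXiv:2606.28878.
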